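\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Sharp phase transition for weakly frustrated Ising models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the nearest-neighbor Ising ferromagnet on $\Z^d$, $d\ge2$, perturbed by a translation-invariant, finite-range interaction that respects the spin-flip symmetry. The perturbation may involve several spins and may have either sign; an example is an antiferromagnetic next-nearest-neighbor coupling. We show that if the perturbation is small, then the model has a single critical temperature and the transition is sharp. Above this temperature the Gibbs measure is unique and exponentially mixing, and below it there is spontaneous magnetization. The main step is to prove that the FKG and Griffiths inequalities survive the perturbation, although their usual hypotheses do not.
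\end{abstract}

\keywords{Ising model, Competing interactions, Sharpness, Correlation inequalities}

\maketitle

\section{Introduction}

This paper is about what happens to the Ising phase transition when the interaction is not exactly ferromagnetic. Take the nearest-neighbor ferromagnet on $\Z^d$ and add a small finite-range interaction which is invariant under translations and under the global spin flip, but is otherwise arbitrary. Standard examples are the $J_1$--$J_2$ model and the ANNNI model \cite{S88}, in which second neighbors are coupled antiferromagnetically. Classical arguments give disorder at high temperature and order at low temperature. Are the two regimes separated by a single critical temperature, and do correlations decay exponentially all the way down to it?

For ferromagnetic pair interactions the answer is yes. The Griffiths inequalities \cite{G67,KS68} make the magnetization monotone in the temperature, and sharpness was proved by Aizenman, Barsky and Fern\'andez \cite{ABF87}. Other proofs are given in \cite{DT16,DRT19}, and extensions to other spin models in \cite{EHL26,PV26}. These results rest on positivity properties that are destroyed by an antiferromagnetic coupling of any size. The difficulty is a real one: a frustrated Ising model can order, disorder and order again as it is cooled \cite{VLO66}.

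Much less is known for perturbations of arbitrary sign. At a fixed temperature above the unperturbed critical one, uniqueness is stable by \cite{DS85,DSS23}, but the allowed size of the perturbation tends to zero as the critical point is approached. In dimension two one can expand around the exact solution. Following Pinson and Spencer, Giuliani, Greenblatt and Mastropietro \cite{GGM12} constructed a critical point in this way and found the scaling limit of the energy correlations; the preprint \cite{O26} treats spin correlations as well. For $d\ge3$ no exact solution is available. To our knowledge, neither sharpness nor the existence of a single transition was known there for the $J_1$--$J_2$ or ANNNI model, however weak the frustration. We prove both, for all small perturbations and all $d\ge2$.

Our starting point is an idea that Szab\'o and Valesin \cite{SV18}, building on \cite{LRV17}, used for percolation on ladder graphs. They design one configuration of a finite box in which a few extra open edges create a connection, whatever happens outside the box. The positive probability of this one configuration then pays for any small change in the law of the box, regardless of its sign. We spend such a margin on repairing monotonicity. Our special configuration is an isolated open cycle with two edges missing. In the random-cluster model it makes these two edges strictly positively correlated, uniformly in the outside configuration. We move the perturbation onto auxiliary variables, where this strict inequality can absorb it.

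Several other ingredients are borrowed. The graphical representation is a variant of that of Edwards and Sokal \cite{ES88}; see \cite{CM97} for representations of more general interactions. Adding a layer of noisy copies to a Gibbs measure is familiar from renormalization \cite{EFS93}. The passage from monotonicity to sharpness follows Duminil-Copin, Raoufi and Tassion \cite{DRT19}, who extended the OSSS inequality \cite{OSSS05} to monotonic measures. Monotonicity under a restricted class of explorations also appears in \cite{AHL26}. For sharpness without positive association in planar Gaussian percolation, see \cite{MRV23}.

\subsection{The model and statement of the results}
Fix $d\ge2$ and $r\ge1$. Let $\Lambda_n=\{-n,\dots,n\}^d$ and $\Lambda_n(x)=x+\Lambda_n$. Distances are taken in the supremum norm, and $\{y,z\}$ always denotes a nearest-neighbor edge. A \emph{perturbation} is a function $\Phi:\{-1,1\}^{\Lambda_r}\to\mathbb R$ with $\Phi(-\sigma)=\Phi(\sigma)$. We write $\|\cdot\|$ for the supremum norm of a function. For $\sigma\in\{-1,1\}^{\Z^d}$ we put $\Phi_x(\sigma)=\Phi((\sigma_{x+y})_{y\in\Lambda_r})$ and $\sigma_A=\prod_{y\in A}\sigma_y$.

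Given $\beta\ge0$, a finite $\Lambda\subset\Z^d$ and $\eta\in\{-1,1\}^{\Z^d}$, define a probability measure on the configurations that agree with $\eta$ outside $\Lambda$ by
\[
\mu^\eta_\Lambda(\sigma)\propto\exp\Big(\beta\sum_{\{y,z\}\cap\Lambda\ne\varnothing}\sigma_y\sigma_z+\beta\sum_{x\in\Lambda+\Lambda_r}\Phi_x(\sigma)\Big).
\]
A \emph{Gibbs measure} is a probability measure whose conditional laws in finite sets are the $\mu^\eta_\Lambda$. A measure is \emph{positively associated} if any two increasing local functions have non-negative covariance. The words ``increasing'' and ``decreasing'' are meant in the weak sense.

Our first result says that the classical correlation inequalities are stable.

\begin{thm}\label{thm:ineq}
For all $0<\beta_0<\beta_1<\infty$ there is $\epsilon=\epsilon(d,r,\beta_0,\beta_1)>0$ such that the following holds if $\|\Phi\|\le\epsilon$. For every $\beta\in[\beta_0,\beta_1]$ there is a Gibbs measure $\mu^+_\beta$ that stochastically dominates all the others. It is translation invariant and positively associated, and for all finite $A,A'\subset\Z^d$,
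\[
\mu^+_\beta(\sigma_A)\ge0,\qquad \mu^+_\beta(\sigma_A\sigma_{A'})\ge\mu^+_\beta(\sigma_A)\,\mu^+_\beta(\sigma_{A'}).
\]
Moreover, $\beta\mapsto\mu^+_\beta(\sigma_A)$ is increasing on $[\beta_0,\beta_1]$.
\end{thm}

Our main result covers all temperatures at once.

\begin{thm}\label{thm:sharp}
There are $\epsilon,c,C>0$, depending only on $d$ and $r$, such that every perturbation with $\|\Phi\|\le\epsilon$ has a critical point $\beta_c=\beta_c(\Phi)\in(0,\infty)$ with the following properties.
\begin{enumerate}
\item[(a)] If $\beta<\beta_c$, there are $c_\beta,C_\beta>0$ such that, for all finite $\Delta\subset\Lambda$, all $\eta,\eta'$ and every event $\mathcal E$ determined by the spins in $\Delta$,
\begin{equation}\label{eq:mix}
|\mu^\eta_\Lambda(\mathcal E)-\mu^{\eta'}_\Lambda(\mathcal E)|\le C_\beta\sum_{y\in\Delta}e^{-c_\beta\dist(y,\Lambda^c)}.
\end{equation}
In particular, the Gibbs measure is unique and its correlations decay exponentially.
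\item[(b)] If $\beta>\beta_c$, there is a Gibbs measure $\mu$ with $\mu(\sigma_0)\ge c\min(\beta-\beta_c,1)$. In particular, the Gibbs measure is not unique.
\item[(c)] If also $\|\Phi'\|\le\epsilon$, then $|\beta_c(\Phi)-\beta_c(\Phi')|\le C\|\Phi-\Phi'\|$.
\end{enumerate}
\end{thm}

Section~\ref{s:lemmas} contains three lemmas on measures on a finite cube, which make no reference to the Ising model. Theorems~\ref{thm:ineq} and~\ref{thm:sharp} are derived from them in Sections~\ref{s:ineq} and~\ref{s:sharp}.

\subsection{Discussion on monotonicity}\label{ss:disc}
If two diagonal neighbors are coupled antiferromagnetically, then they are negatively correlated given all the other spins. So the FKG lattice condition fails, and no comparison with a fixed ferromagnet can be expected to resolve a window of width $\|\Phi\|$ around the critical point.

The failure comes from conditioning on too much. Suppose that we see the spins only through noise. Each observation then acts as a bounded external field, and the nearest-neighbor path between the two spins is never cut. In the unperturbed model, nearby observations therefore satisfy the lattice condition with a uniform margin. Since the noise is an invertible linear map, the perturbation can be rewritten exactly as an interaction between the observations. If it is small, it fits inside the margin.

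The enlarged system is monotonic as long as the observations near a point are revealed before the true variables there. This turns out to be enough for the decision tree argument of \cite{DRT19}. We apply the construction twice, to the spins and to the edges of a random-cluster representation.

\section{Coupling lemmas}\label{s:lemmas}

Let $I$ be a finite set. For a function $g$ on $\{0,1\}^I$, let $\nabla_ig$ be its increment when $\omega_i$ is switched from $0$ to $1$. A probability measure $\nu$ on $\{0,1\}^I$ with full support is \emph{monotonic} if $\nabla_i\nabla_j\log\nu\ge0$ for all $i\ne j$. This is the lattice condition of \cite{FKG71}.

We use the following facts from \cite[Chapter~2]{G06}. The measure $\nu$ is monotonic if and only if $\nu(f\mid\omega_A)$ is increasing in $\omega_A=(\omega_i)_{i\in A}$ for every $A\subset I$ and every increasing $f$. Monotonic measures are positively associated. Their marginals and their conditional laws given some coordinates are again monotonic.

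We write $\preceq$ for stochastic domination. If $\mu$ is positively associated and $\mu'$ has a decreasing density with respect to $\mu$, then $\mu'\preceq\mu$. If the density is increasing, then $\mu\preceq\mu'$.

The first lemma extracts a margin from a single configuration.

\begin{lemma}\label{lem:margin}
Let $\nu$ be monotonic. Assume that, given all the other coordinates, each coordinate takes each value with probability at least $\gamma>0$.
\begin{enumerate}
\item[(a)] Let $i,j$ be distinct elements of $N\subset I$. Suppose that there is a configuration $\bar\omega$ on $N\setminus\{i,j\}$ such that $\nabla_i\nabla_j\log\nu(\omega)\ge a\ge0$ whenever $\omega$ extends $\bar\omega$. Then $\Cov_\nu(\omega_i,\omega_j)\ge a\gamma^{|N|+2}$.
\item[(b)] For distinct $i,j,l$ we have $\Cov_\nu(\omega_i,\omega_j)\ge\Cov_\nu(\omega_i,\omega_l)\Cov_\nu(\omega_l,\omega_j)$.
\end{enumerate}
\end{lemma}

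\begin{proof}
For any $A\subset I$,
\[
\Cov_\nu(\omega_i,\omega_j)=\nu\big(\Cov_\nu(\omega_i,\omega_j\mid\omega_A)\big)+\Cov_\nu\big(\nu(\omega_i\mid\omega_A),\nu(\omega_j\mid\omega_A)\big),
\]
and both covariances on the right are non-negative. For (a), take $A=I\setminus\{i,j\}$ and let $(p_{st})$ be the conditional law of $(\omega_i,\omega_j)$. With probability at least $\gamma^{|N|-2}$ the configuration extends $\bar\omega$. In that case the conditional covariance is $p_{11}p_{00}-p_{10}p_{01}\ge(e^a-1)p_{10}p_{01}\ge a\gamma^4$. For (b), take $A=\{l\}$. The last term is then $\Cov_\nu(\omega_i,\omega_l)\Cov_\nu(\omega_l,\omega_j)/\Var_\nu(\omega_l)$.
\end{proof}

For the rest of the section, fix $K\ge1$, $\kappa>0$, a monotonic measure $\nu$, and non-empty sets $S_x\subset N_x\subset I$ indexed by a finite set $X$. We assume that $|S_x|\le K$, that each $i\in I$ lies in at most $K$ of the sets $S_x$, and that the following margin condition holds.
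\begin{enumerate}
\item[(M)] Let $x\in X$. Let $\nu'$ be obtained from $\nu$ by tilting with $\exp(\sum_lh_l\omega_l)$, where all $|h_l|\le K$, and then conditioning on the values of any set of coordinates outside $N_x$. Then $\Cov_{\nu'}(\omega_i,\omega_j)\ge\kappa$ for all distinct $i,j\in S_x$.
\end{enumerate}
Given functions $U_x$ that depend only on $\omega_{S_x}$, we study the probability measure
\begin{equation}\label{eq:mu}
\mu(\omega)\propto\nu(\omega)\prod_{x\in X}e^{U_x(\omega)}.
\end{equation}

Let $B_x=\{x\}\times S_x$ and $B=\bigcup_xB_x$. Configurations on $I\cup B$ are written $\xi=(\omega,\zeta)$. We call $A\subset I\cup B$ \emph{admissible} if, for every $x$,
\[
A\cap N_x\ne\varnothing\quad\Longrightarrow\quad B_x\subset A.
\]

\begin{lemma}\label{lem:absorb}
There is $\delta=\delta(K,\kappa)>0$ such that, if $\|U_x\|\le\delta$ for all $x$, then $\mu$ is the $\omega$-marginal of a measure $\hat\mu$ with full support on $\{0,1\}^{I\cup B}$ which satisfies:
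\begin{enumerate}
\item[(a)] $\hat\mu$, and hence $\mu$, is positively associated;
\item[(b)] $\hat\mu(f\mid\xi_A)$ is increasing in $\xi_A$ for every admissible $A$ and every increasing $f$;
\item[(c)] for $b\in B_x$, the function $\hat\mu(\zeta_b\mid\omega)$ depends only on $\omega_{S_x}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the Markov kernel $Q$ on $\{0,1\}$ and its inverse,
\[
Q=\frac13\begin{pmatrix}2&1\\1&2\end{pmatrix},\qquad Q^{-1}=\begin{pmatrix}2&-1\\-1&2\end{pmatrix}.
\]
Let $w_x=(Q^{-1})^{\otimes S_x}e^{U_x}$, viewed as a function of $\zeta_{B_x}$. Since $Q^{-1}$ preserves constants, $\|w_x-1\|\le3^K(e^\delta-1)$. We choose $\delta$ so small that this implies
\begin{equation}\label{eq:w}
w_x>0\qquad\text{and}\qquad4\|\log w_x\|\le\log(1+4\kappa/9).
\end{equation}
Define
\[
\hat\nu(\omega,\zeta)=\nu(\omega)\prod_{(x,i)\in B}Q(\omega_i,\zeta_{(x,i)}),\qquad\hat\mu(\omega,\zeta)\propto\hat\nu(\omega,\zeta)\prod_{x\in X}w_x(\zeta_{B_x}).
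\]
The sum over $\zeta$ factorizes over $x$, and $Q^{\otimes S_x}w_x=e^{U_x}$. Hence the $\omega$-marginal of $\hat\mu$ is $\mu$, and (c) holds. The measure $\hat\nu$ is monotonic, because the mixed increment of $\log Q$ is $\log4>0$.

Fix an admissible $A$ and let $A'=A\cup B$. Let $\hat\nu_{A'}$ be the marginal of $\hat\nu$ on $A'$, and define a probability measure on $\{0,1\}^{A'}$ by
\[
\lambda\propto\hat\nu_{A'}\prod_{x:\,B_x\not\subset A}w_x.
\]
We show that $\lambda$ is monotonic. The marginal $\hat\nu_{A'}$ is monotonic and the sets $B_x$ are disjoint. So we only need to consider distinct $b=(x,i)$ and $b'=(x,j)$ with $B_x\not\subset A$. By admissibility, $A\cap N_x=\varnothing$.

Condition $\hat\nu$ on the coordinates in $A'\setminus\{b,b'\}$. Each conditioned coordinate of $\zeta$ tilts one coordinate of $\omega$ by $\pm\log2$. The conditional law of $\omega$ is therefore one of the measures $\nu'$ in (M). Given $\omega$, the variables $\zeta_b$ and $\zeta_{b'}$ are independent, with means $(1+\omega_i)/3$ and $(1+\omega_j)/3$. Thus the conditional law $(p_{st})$ of $(\zeta_b,\zeta_{b'})$ satisfies
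\[
p_{11}p_{00}-p_{10}p_{01}=\tfrac19\Cov_{\nu'}(\omega_i,\omega_j)\ge\kappa/9.
\]
Using $p_{10}p_{01}\le1/4$ and \eqref{eq:w}, we obtain
\[
\nabla_b\nabla_{b'}\log\lambda=\log\frac{p_{11}p_{00}}{p_{10}p_{01}}+\nabla_b\nabla_{b'}\log w_x\ge\log(1+4\kappa/9)-4\|\log w_x\|\ge0.
\]
So $\lambda$ is monotonic.

Let $f$ be increasing. All the $w_x$ are functions of $\xi_{A'}$, so $\tilde f:=\hat\mu(f\mid\xi_{A'})$ equals $\hat\nu(f\mid\xi_{A'})$, which is increasing. The factors omitted from $\lambda$ are functions of $\xi_A$, so $\hat\mu(f\mid\xi_A)=\lambda(\tilde f\mid\xi_A)$. This proves (b).

For (a), take $A=\varnothing$, so that $\lambda$ is the law of $\zeta$ under $\hat\mu$. For increasing $f$ and $g$,
\[
\hat\mu(fg)=\lambda\big(\hat\nu(fg\mid\zeta)\big)\ge\lambda(\tilde f\tilde g)\ge\lambda(\tilde f)\lambda(\tilde g)=\hat\mu(f)\hat\mu(g).\qedhere
\]
\end{proof}

A \emph{decision tree} for a function $f$ queries coordinates one at a time, each choice depending on the values seen so far, and stops at a moment when these values determine $f$. The next lemma is a version of \cite[Theorem~1.1]{DRT19} for the measure $\mu$, which need not be monotonic. The proof uses the coupling of that paper, run along admissible sets.

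\begin{lemma}\label{lem:osss}
Assume that $\|U_x\|\le\delta$ for all $x$. Let $f:\{0,1\}^I\to\{0,1\}$ be increasing and let $T$ be a decision tree for $f$. For $N\subset I$, let $R(N)$ be the $\mu$-probability that $T$ queries some coordinate in $N$. Then
\[
\Var_\mu(f)\le\sum_{i\in I}\Big(R(\{i\})+K\sum_{x:\,i\in S_x}R(N_x)\Big)\Cov_\mu(f,\omega_i).
\]
\end{lemma}

\begin{proof}
We extend $T$ to a rule that reveals all $m=|I\cup B|$ coordinates, one per step. Before $T$ queries $i$, we reveal the unrevealed coordinates of every $B_x$ with $i\in N_x$. Let $\tau$ be the number of steps made when $T$ stops. After step $\tau$ we reveal the rest of $B$, and then the rest of $I$. The revealed set is admissible at all times.

Let $Z_1,\dots,Z_m,Z'_1,\dots,Z'_m$ be independent and uniform on $[0,1]$. To \emph{sample} a coordinate with input $u$ means to set it to $1$ exactly when $u$ exceeds its conditional $\hat\mu$-probability of being $0$, given the values sampled before. Run the rule, sampling at step $s$ with input $Z_s$. This defines $\tau$ and an order $o_1,\dots,o_m$ of the coordinates. Both $o_s$ and the event $\{s\le\tau\}$ are determined by $Z_{<s}$. For $0\le t\le m$, let $Y^t$ be the configuration obtained by sampling in this same order with inputs
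\[
Z'_1,\dots,Z'_t,Z_{t+1},\dots,Z_m.
\]

Let $\mathcal G^t_s=\sigma(Z_{\le s\vee t},Z'_{\le s\wedge t})$. This $\sigma$-field determines $o_1,\dots,o_{s+1}$ and the values of $Y^t$ at $o_1,\dots,o_s$, and it is independent of the input of $Y^t$ at step $s+1$. Hence, for any function $g$, the right-hand side of \eqref{eq:mart} is a martingale in $s$ with final value $g(Y^t)$. This gives
\begin{equation}\label{eq:mart}
\E[g(Y^t)\mid\mathcal G^t_s]=\hat\mu(g\mid\xi=Y^t\text{ at }o_1,\dots,o_s).
\end{equation}
Taking $s=0$, we see that $Y^t$ has law $\hat\mu$ given $Z_{\le t}$. The event $\{\tau=t\}$ is determined by $Z_{\le t}$, and on this event so is $f(Y^0)$. So $f(Y^\tau)$ is an independent copy of $f(Y^0)$, and
\begin{equation}\label{eq:tel}
2\Var_\mu(f)=\E|f(Y^\tau)-f(Y^0)|\le\sum_{t=1}^m\E\big[\mathbf 1_{t\le\tau}\,|f(Y^t)-f(Y^{t-1})|\big].
\end{equation}

Fix $t$ and condition on $Z_{<t}$. This fixes $A=\{o_1,\dots,o_{t-1}\}$ and $l=o_t$, and both $Y^{t-1}$ and $Y^t$ have law $\hat\mu$. They have a common restriction $Y_A$ to $A$ and use the same inputs after step $t$. By Lemma~\ref{lem:absorb}(b) and induction on the later steps, they are ordered in the same way as their values at $l$. Therefore
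\[
|f(Y^t)-f(Y^{t-1})|=f(Y^t)Y^t_l+f(Y^{t-1})Y^{t-1}_l-f(Y^t)Y^{t-1}_l-f(Y^{t-1})Y^t_l.
\]
Each of the first two products has expectation $\hat\mu(f\xi_l)$.

If we also condition on $Z'_{<t}$, each of the last two products has expectation
\[
\hat\mu(f\mid\xi_A=Y_A)\,\hat\mu(\xi_l\mid\xi_A=Y_A).
\]
For the third product this follows from \eqref{eq:mart}, since $Y^{t-1}_l$ is $\mathcal G^t_{t-1}$-measurable. For the fourth it follows from \eqref{eq:mart} and independence, since $Y^{t-1}$ is now a function of $Z_{\ge t}$ and $Y^t_l$ is a function of $Z'_t$. Both factors are increasing in $Y_A$ by Lemma~\ref{lem:absorb}(b). By Lemma~\ref{lem:absorb}(a), the average of their product is at least $\hat\mu(f)\hat\mu(\xi_l)$. So $\E[|f(Y^t)-f(Y^{t-1})|\mid Z_{<t}]\le2\Cov_{\hat\mu}(f,\xi_l)$, and \eqref{eq:tel} yields
\[
\Var_\mu(f)\le\sum_{i\in I}R(\{i\})\Cov_\mu(f,\omega_i)+\sum_{x\in X}R(N_x)\sum_{b\in B_x}\Cov_{\hat\mu}(f,\zeta_b).
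\]

Finally, let $b\in B_x$. By Lemma~\ref{lem:absorb}(c), the function $\sum_{i\in S_x}\omega_i-\hat\mu(\zeta_b\mid\omega)$ is increasing. Hence $\Cov_{\hat\mu}(f,\zeta_b)\le\sum_{i\in S_x}\Cov_\mu(f,\omega_i)$. Since $|B_x|\le K$, the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm:ineq}}\label{s:ineq}

In this section $\beta\in[\beta_0,\beta_1]$ and $\|\Phi\|\le\epsilon$. All constants, including $\epsilon$, depend only on $d,r,\beta_0,\beta_1$. The sets $\Lambda\subset\Lambda'\subset\Z^d$ are finite, and $\Lambda^\circ=\{x:\Lambda_r(x)\subset\Lambda\}$. We introduce two families of measures, one on spins and one on edges. In both, the terms of the perturbation that cross the boundary are replaced by a positive bias.

The first family lives on spin configurations that equal $+1$ outside $\Lambda$:
\[
\pi_\Lambda(\sigma)\propto\exp\Big(\beta\sum_{\{y,z\}\cap\Lambda\ne\varnothing}\sigma_y\sigma_z+\beta\sum_{x\in\Lambda^\circ}\Phi_x(\sigma)+\sum_{x\notin\Lambda^\circ}\ \sum_{y\in\Lambda_r(x)\cap\Lambda}\sigma_y\Big).
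\]
If $\Delta+\Lambda_{2r}\subset\Lambda$, then every $x$ with $\Lambda_r(x)\cap\Delta\neq\varnothing$ lies in $\Lambda^\circ$. So the conditional laws of $\pi_\Lambda$ in such a set $\Delta$ are the $\mu^\eta_\Delta$.

\begin{claim}\label{cl:spin}
If $\epsilon$ is small, then $\pi_\Lambda$ is positively associated, $\mu^\eta_\Lambda\preceq\pi_\Lambda$ for every $\eta$, and $\pi_{\Lambda'}\preceq\pi_\Lambda$.
\end{claim}

For the second family, we give each term $\Phi_x$ its own edges. Let $S_x$ be a copy of the set of nearest-neighbor edges inside $\Lambda_r(x)$, with different $x$ giving disjoint copies. The union of the $S_x$ is the edge set of a multigraph on $\Z^d$ in which each lattice edge has $M=2r(2r+1)^{d-1}$ parallel copies. For an edge $e$, let $\chi_e(\sigma)$ be the indicator that its endpoints carry the same spin. Put $v=\exp(2\beta/M)-1$ and $p=v/(1+v)$. If $e$ has endpoints $y$ and $z$, then
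\begin{equation}\label{eq:split}
(1+v\chi_e(\sigma))^M=\exp(\beta+\beta\sigma_y\sigma_z).
\end{equation}

Since $\Lambda_r$ is connected and $\Phi$ is even, we can write $\Phi(\sigma)=\Psi((\chi_e(\sigma))_{e\in S_0})$. We set $\Psi=0$ on the patterns that do not come from a spin configuration. For $\omega\in\{0,1\}^{S_0}$, let
\[
W(\omega)=\sum_{a\in\{0,1\}^{S_0}}\exp(\beta\Psi(a))\prod_{e:\,a_e=1}\frac{\omega_e}{p}\prod_{e:\,a_e=0}\Big(1-\frac{\omega_e}{p}\Big).
\]
This is a smooth function of $(\beta,\Phi)$, and $W\equiv1$ when $\Phi=0$. So, for small $\epsilon$, the function $U=U^\Phi=\log W$ is well defined and
\begin{equation}\label{eq:U}
\|U\|+\|\partial_\beta U\|\le C_1\|\Phi\|,\qquad\|U^\Phi-U^{\Phi'}\|\le C_1\|\Phi-\Phi'\|.
\end{equation}
We assume that $2C_1\epsilon\le\min(\log2,1/M)$, and write $U_x$ for the translate of $U$ to $S_x$.

We identify an edge configuration with its set of open edges. If the $\omega_e$ are independent with means $p\chi_e(\sigma)$, then $W(\omega)$ has mean $\exp(\beta\Phi(\sigma))$. Equivalently,
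\begin{equation}\label{eq:ES}
\sum_{\omega\subset S_x}\exp(U_x(\omega))\prod_{e\in\omega}v\chi_e(\sigma)=\exp(\beta\Phi_x(\sigma))\prod_{e\in S_x}(1+v\chi_e(\sigma)).
\end{equation}

Let $E_\Lambda$ be the set of edges of the multigraph with at least one endpoint in $\Lambda$. The \emph{clusters} of $\omega$ are the components of the graph $(\Z^d,\omega)$, and $k_\Lambda(\omega)$ is the number of clusters contained in $\Lambda$. For $\omega\subset E_\Lambda$, define
\begin{equation}\label{eq:phi}
\phi_\Lambda(\omega)\propto v^{|\omega|}\,2^{k_\Lambda(\omega)}\prod_{x\in\Lambda^\circ}\exp(U_x(\omega))\prod_{x\notin\Lambda^\circ}2^{|\omega\cap S_x|}.
\end{equation}
This has the form \eqref{eq:mu} with $I=E_\Lambda$ and $X=\Lambda^\circ$. We take $K=d|\Lambda_r|$ and $N_x=E_{\Lambda_r(x)}$.

\begin{claim}\label{cl:edge}
If $\epsilon$ is small, then Lemmas~\ref{lem:absorb} and~\ref{lem:osss} apply to $\phi_\Lambda$. In particular, $\phi_\Lambda$ is positively associated. Moreover, for every increasing function $f$ of the edges in $E_\Lambda$,
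\begin{align}
\phi_{\Lambda'}(f)&\le\phi_\Lambda(f),\label{eq:vol}\\
\frac{d}{d\beta}\phi_\Lambda(f)&\ge\frac1M\sum_{e\in E_\Lambda}\Cov_{\phi_\Lambda}(f,\omega_e)\ge0.\label{eq:russo}
\end{align}
\end{claim}

For $A\subset\Lambda$, let $F_A$ be the event that every cluster contained in $\Lambda$ has an even number of vertices of $A$. This event is increasing.

\begin{claim}\label{cl:link}
Let $\epsilon$ be small. There is a measure $\rho_\Lambda$ on spin configurations whose conditional laws in $\Delta$ are the $\mu^\eta_\Delta$ whenever $\Delta+\Lambda_{2r}\subset\Lambda$, and such that, for all $A\subset\Lambda$ and all $\eta$,
\[
\mu^\eta_\Lambda(\sigma_A)\le\phi_\Lambda(F_A)=\rho_\Lambda(\sigma_A).
\]
\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
By Claim~\ref{cl:spin}, the measures $\pi_\Lambda$ decrease to a limit $\mu^+_\beta$ as $\Lambda\uparrow\Z^d$. The limit does not depend on the exhausting sequence, so it is translation invariant. It is a positively associated Gibbs measure. Any Gibbs measure is a mixture of the $\mu^\eta_\Lambda$, so it is dominated by every $\pi_\Lambda$ and hence by $\mu^+_\beta$.

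Let $\rho$ be a limit point of the measures $\rho_{\Lambda_n}$. It is a Gibbs measure, so $\rho\preceq\mu^+_\beta$. On the other hand, Claim~\ref{cl:link} gives $\mu^+_\beta(\sigma_y)\le\rho(\sigma_y)$ for all $y$. The two configurations in a monotone coupling must then coincide, and $\rho=\mu^+_\beta$. Thus
\begin{equation}\label{eq:limit}
\mu^+_\beta(\sigma_A)=\lim_{n\to\infty}\phi_{\Lambda_n}(F_A).
\end{equation}
The right-hand side is non-negative, and it is increasing in $\beta$ by \eqref{eq:russo}. Finally, $\sigma_A\sigma_{A'}=\sigma_{A\triangle A'}$ and $F_A\cap F_{A'}\subset F_{A\triangle A'}$. So the remaining inequality follows from the positive association of $\phi_{\Lambda_n}$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:spin}]
Write $\sigma_y=2\omega_y-1$. We apply Lemma~\ref{lem:absorb} with $I=\Lambda$, $X=\Lambda^\circ$ and $K=d|\Lambda_r|$. Both sets attached to $x$ are $\Lambda_r(x)$, and the perturbing function is $\beta\Phi_x$. The reference measure $\nu$ is a nearest-neighbor ferromagnet with bounded fields, so it is monotonic.

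Every $\nu'$ in (M) satisfies the assumption of Lemma~\ref{lem:margin} on its free coordinates, with a constant $\gamma$. Also, $\nabla_y\nabla_z\log\nu'=4\beta$ for neighbors $y,z\in\Lambda_r(x)$. Part (a) of that lemma, with $N=\{y,z\}$, bounds their covariance below by $4\beta_0\gamma^4$. Applying part (b) along a shortest path gives (M) with $\kappa=\min(4\beta_0\gamma^4,1)^{2dr}$. So $\pi_\Lambda$ is positively associated if $\beta_1\epsilon\le\delta(K,\kappa)$.

Now consider either $\mu^\eta_\Lambda$, or $\pi_{\Lambda'}$ conditioned on the spins $\eta$ outside $\Lambda$. The law of the spins in $\Lambda$ has a density with respect to $\pi_\Lambda$ proportional to
\[
\exp\Big(\beta\sum_{\{y,z\}:\,y\in\Lambda,\,z\notin\Lambda}\sigma_y(\eta_z-1)+\sum_{x\in D}\Big[\beta\Phi_x(\sigma)-\sum_{y\in\Lambda_r(x)\cap\Lambda}\sigma_y\Big]\Big),
\]
where $\sigma$ is extended by $\eta$. Here $D=(\Lambda+\Lambda_r)\setminus\Lambda^\circ$ in the first case and $D=(\Lambda')^\circ\setminus\Lambda^\circ$ in the second. If $\beta_1\epsilon\le1$, this density is decreasing, and both dominations follow.
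\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:edge}]
The reference measure $\nu$ is \eqref{eq:phi} with $U=0$. It is a wired random-cluster measure with cluster weight $2$ and edge weights $v$ or $2v$, so it is monotonic \cite[Chapter~3]{G06}. Every $\nu'$ in (M) again satisfies the assumption of Lemma~\ref{lem:margin} with a constant $\gamma$.

Let $x\in\Lambda^\circ$ and let $i,j\in S_x$ be distinct. The graph $(\Lambda_r(x),S_x)$ is $2$-connected because $d\ge2$, so it has a cycle through $i$ and $j$. Define $\bar\omega$ on $N_x\setminus\{i,j\}$ by opening the other edges of this cycle and closing everything else.

If $\omega$ extends $\bar\omega$, then the vertices of the cycle are cut off from all other vertices, whatever the state of the edges outside $N_x$. They form two clusters if $i$ and $j$ are both closed, and one cluster otherwise. These clusters are contained in $\Lambda$. Hence $\nabla_i\nabla_j\log\nu'(\omega)=\log2$. Lemma~\ref{lem:margin}(a) now gives (M) with $\kappa=\gamma^{|N_x|+2}\log2$, which does not depend on $\Lambda$, $x$ or $\Phi$. By \eqref{eq:U}, the two lemmas apply once $C_1\epsilon\le\delta(K,\kappa)$.

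To prove \eqref{eq:vol}, condition $\phi_{\Lambda'}$ on the edges outside $E_\Lambda$. The resulting law has a density with respect to $\phi_\Lambda$ proportional to
\[
2^{k_{\Lambda'}(\omega)-k_\Lambda(\omega)}\prod_{x\in(\Lambda')^\circ\setminus\Lambda^\circ}g_x(\omega),\qquad g_x(\omega):=\exp(U_x(\omega))\,2^{-|\omega\cap S_x\cap E_\Lambda|}.
\]
Each $g_x$ is decreasing in the edges of $E_\Lambda$, since $2\|U\|\le\log2$. The difference $k_{\Lambda'}-k_\Lambda$ counts the clusters that meet $\Lambda'\setminus\Lambda$ and stay in $\Lambda'$. This number cannot grow when two clusters merge. So the density is decreasing, and \eqref{eq:vol} follows.

Let $G(\omega)$ be the logarithm of the right-hand side of \eqref{eq:phi}. Each edge lies in exactly one $S_x$, and $\partial_\beta\log v\ge2/M$. Hence
\begin{equation}\label{eq:G}
\nabla_e\,\partial_\beta G\ge2/M-2\|\partial_\beta U\|\ge1/M\qquad\text{for all }e\in E_\Lambda.
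\end{equation}
So $\partial_\beta G-|\omega|/M$ is increasing. Since $\frac{d}{d\beta}\phi_\Lambda(f)=\Cov_{\phi_\Lambda}(f,\partial_\beta G)$, positive association gives \eqref{eq:russo}.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:link}]
Consider pairs $(\sigma,\omega)$ with $\sigma=+1$ outside $\Lambda$ and $\omega\subset E_\Lambda$, weighted by
\[
\prod_{e\in\omega}v\chi_e(\sigma)\prod_{x\in\Lambda^\circ}\exp(U_x(\omega))\prod_{x\notin\Lambda^\circ}2^{|\omega\cap S_x|}.
\]
The law of $\omega$ is $\phi_\Lambda$. Let $\rho_\Lambda$ be the law of $\sigma$. By \eqref{eq:ES} and \eqref{eq:split}, it has the stated conditional laws. Given $\omega$, the clusters contained in $\Lambda$ carry independent uniform signs and the other clusters carry $+1$. So $\rho_\Lambda(\sigma_A)=\phi_\Lambda(F_A)$.

Next consider pairs with $\sigma=\eta$ outside $\Lambda$ and $\omega\subset\bigcup_{x\in\Lambda+\Lambda_r}S_x$, weighted by
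\[
\prod_{e\in\omega}v\chi_e(\sigma)\prod_{x\in\Lambda+\Lambda_r}\exp(U_x(\omega)).
\]
This edge set contains $E_\Lambda$. By \eqref{eq:ES} and \eqref{eq:split}, the law of $\sigma$ is $\mu^\eta_\Lambda$. Given $\omega$, the clusters contained in $\Lambda$ again carry independent uniform signs. So $\mu^\eta_\Lambda(\sigma_A)$ is at most the probability of $F_A$.

Condition on the edges outside $E_\Lambda$ and sum over $\sigma$. The law of $\omega\cap E_\Lambda$ then has a density with respect to $\phi_\Lambda$ proportional to
\[
\mathbf 1_{H}(\omega)\prod_{x\in(\Lambda+\Lambda_r)\setminus\Lambda^\circ}g_x(\omega).
\]
Here $H$ is the event that no cluster of $\omega\cap E_\Lambda$ contains two vertices $y,z\notin\Lambda$ with $\eta_y\ne\eta_z$. This density is decreasing, so the probability of $F_A$ is at most $\phi_\Lambda(F_A)$.
\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}\label{s:sharp}

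We first reduce the problem to a compact range of temperatures, using the classical arguments of Dobrushin and Peierls.

\begin{claim}\label{cl:ends}
There are $0<2\beta_0<\beta_1/2<\infty$, depending only on $d$ and $r$, such that the following holds if $\|\Phi\|\le1/(2M)$. For $\beta\le2\beta_0$ we have \eqref{eq:mix}, and for $\beta\ge\beta_1/2$ there is a Gibbs measure $\mu$ with $\mu(\sigma_0)\ge1/2$.
\end{claim}

\begin{proof}
The conditional probability that $\sigma_y=+1$, given the other spins, depends only on the spins in $\Lambda_{2r}(y)$. For small $\beta$, any two of its values differ by at most $1/(2|\Lambda_{2r}|)$. Couple the heat-bath dynamics of $\mu^\eta_\Lambda$ and $\mu^{\eta'}_\Lambda$ by updating the same site with the same uniform variable. A stationary law of this joint chain is a coupling of the two measures. Its disagreement probabilities satisfy $a_y\le\frac12\max_{z\in\Lambda_{2r}(y)}a_z$ for $y\in\Lambda$. Iterating gives $a_y\le2^{-\dist(y,\Lambda^c)/(2r)}$, and hence \eqref{eq:mix}.

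Now take $\eta\equiv+1$ and $\Lambda=\Lambda_n$. If $\sigma_0=-1$, let $D$ be the minus cluster of the origin together with the finite components of its complement. Both $D$ and $D^c$ are connected, and the spins disagree along each of the $\ell$ edges between them. Flipping the spins in $D$ raises the nearest-neighbor sum by $2\ell$. Since $\Phi$ is even, it changes $\Phi_x$ only if $\Lambda_r(x)$ contains one of these $\ell$ edges, which happens for at most $M\ell$ values of $x$. So a given $D$ occurs with probability at most $\exp(-2\beta\ell+2\beta M\|\Phi\|\ell)\le e^{-\beta\ell}$.

There are at most $C(d)^\ell$ possible sets $D$ with $\ell$ boundary edges (see, e.g., \cite{LM98}). Thus $\mu^\eta_{\Lambda_n}(\sigma_0)\ge1/2$ for all $n$ if $\beta$ is large. Any limit point of these measures is the required Gibbs measure.
\end{proof}

\emph{From now on, $\beta_0$ and $\beta_1$ are those of Claim~\ref{cl:ends}, and $\epsilon\le1/(2M)$ is small enough for Section~\ref{s:ineq} to apply on $[\beta_0,\beta_1]$.} Let $\partial\Lambda_n(y)$ be the set of vertices at distance $n$ from $y$, with $\partial\Lambda_n=\partial\Lambda_n(0)$. Write $\leftrightarrow$ for connection by an open path, and put
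\[
\theta_n(\beta)=\phi_{\Lambda_{2n}}(0\leftrightarrow\partial\Lambda_n),\qquad\Sigma_n=\sum_{k=0}^{n-1}\theta_k.
\]
Note that $\theta_0=1$. The theorem will follow from a differential inequality.

\begin{claim}\label{cl:diff}
There is $c_1=c_1(d,r)>0$ such that $\theta_n'\ge c_1\dfrac{n}{\Sigma_n}\theta_n$ on $[\beta_0,\beta_1]$, for all $n\ge1$.
\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
We use \cite[Lemma~3.1]{DRT19}, which reads as follows after a shift of the interval. Let $(f_n)_{n\ge0}$ be a pointwise convergent, uniformly bounded sequence of non-negative, increasing, differentiable functions on $[\beta_0,\beta_1]$. Suppose that $f_n'\ge nf_n/\sum_{k<n}f_k$ for all $n\ge1$. Then there is $\beta_c\in[\beta_0,\beta_1]$ such that $f_n(\beta)$ decays exponentially in $n$ for $\beta<\beta_c$, and $\lim_nf_n(\beta)\ge\beta-\beta_c$ for $\beta>\beta_c$.

Let $m_n=\phi_{\Lambda_n}(F_{\{0\}})=\phi_{\Lambda_n}(0\leftrightarrow\partial\Lambda_{n+1})$. By \eqref{eq:vol},
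\begin{equation}\label{eq:mtheta}
m_n\le\theta_{\lfloor n/2\rfloor}\qquad\text{and}\qquad\theta_{n+1}\le m_n.
\end{equation}
Together with \eqref{eq:limit}, this shows that $\theta_n(\beta)\to\mu^+_\beta(\sigma_0)$. So the lemma applies to $f_n=\theta_n/c_1$, and it defines $\beta_c$. By Claim~\ref{cl:ends}, the magnetization $\mu^+_\beta(\sigma_0)$ vanishes on $[\beta_0,2\beta_0]$ and is at least $1/2$ on $[\beta_1/2,\beta_1]$. Hence $\beta_c\in[2\beta_0,\beta_1/2]$.

For $\beta\in(\beta_c,\beta_1]$ we have $\mu^+_\beta(\sigma_0)\ge c_1(\beta-\beta_c)$. Larger $\beta$ are covered by Claim~\ref{cl:ends}. This proves (b); non-uniqueness follows by flipping all spins.

For (a), we may assume that $\beta\in(2\beta_0,\beta_c)$. Then $m_n$ decays exponentially by \eqref{eq:mtheta}. Let $y\in\Lambda$ and $n=\dist(y,\Lambda^c)-1$. If $n\ge2r$, Claims~\ref{cl:spin} and~\ref{cl:link} give
\[
\pi_\Lambda(\sigma_y)\le\pi_{\Lambda_n}(\sigma_0)\le\max_\eta\mu^\eta_{\Lambda_{n-2r}}(\sigma_0)\le m_{n-2r}.
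\]
Also, $\mu^\eta_\Lambda(\sigma_y)=-\mu^{-\eta}_\Lambda(\sigma_y)\ge-\pi_\Lambda(\sigma_y)$. So, in a monotone coupling of $\mu^\eta_\Lambda$ and $\pi_\Lambda$, the spins at $y$ disagree with probability at most $\pi_\Lambda(\sigma_y)$. The same holds for $\eta'$. The left-hand side of \eqref{eq:mix} is therefore at most $2\sum_{y\in\Delta}\pi_\Lambda(\sigma_y)$, which proves (a).

For (c), let $s=2MC_1\|\Phi-\Phi'\|$. Reducing $\epsilon$, we may assume that $s<\beta_1/2$. Take $\beta\in(\beta_c(\Phi),\beta_1-s)$. By \eqref{eq:G} and \eqref{eq:U}, the measure $\phi_\Lambda$ with parameters $(\beta+s,\Phi')$ has an increasing density with respect to the one with parameters $(\beta,\Phi)$. By \eqref{eq:limit}, the magnetization at $(\beta+s,\Phi')$ is positive. Letting $\beta\downarrow\beta_c(\Phi)$ gives $\beta_c(\Phi')\le\beta_c(\Phi)+s$. Exchanging $\Phi$ and $\Phi'$ completes the proof.
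\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:diff}]
Write $\phi=\phi_{\Lambda_{2n}}$ and let $f$ be the indicator of $\{0\leftrightarrow\partial\Lambda_n\}$. We use the decision trees of \cite{DRT19}. For $1\le k\le n$, the tree $T_k$ repeatedly queries a new edge inside $\Lambda_n$ with an endpoint already known to be connected to $\partial\Lambda_k$, and stops when no such edge is left. It determines $f$, because every path from $0$ to $\partial\Lambda_n$ meets $\partial\Lambda_k$.

If $T_k$ queries an edge with an endpoint in $\Lambda_r(x)$, then some $y\in\Lambda_{r+1}(x)\cap\Lambda_n$ is connected to $\partial\Lambda_k$. So the coefficient of an edge $e\in S_x$ in Lemma~\ref{lem:osss} is at most
\[
(K+1)\sum_{y\in\Lambda_{r+1}(x)\cap\Lambda_n}\phi(y\leftrightarrow\partial\Lambda_k).
\]

Fix $y\in\Lambda_n$ and let $j=\big\lfloor\frac12|k-\dist(0,y)|\big\rfloor$. Then $j\le n-1$ and $\Lambda_{2j}(y)\subset\Lambda_{2n}$. By \eqref{eq:vol},
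\[
\phi(y\leftrightarrow\partial\Lambda_k)\le\phi(y\leftrightarrow\partial\Lambda_j(y))\le\theta_j.
\]
Each value of $j$ arises from at most four values of $k$, so $\sum_{k=1}^n\phi(y\leftrightarrow\partial\Lambda_k)\le4\Sigma_n$. We now average the bound of Lemma~\ref{lem:osss} over $k$ and apply \eqref{eq:russo}. With $C_2=4(K+1)|\Lambda_{r+1}|$, we obtain
\[
\theta_n(1-\theta_n)\le C_2\frac{\Sigma_n}{n}\sum_e\Cov_\phi(f,\omega_e)\le C_2M\frac{\Sigma_n}{n}\,\theta_n'.
\]

By \eqref{eq:phi}, each edge is closed with probability at least $1/(1+2v)$ given all the others. Closing the $2dM$ edges at the origin shows that $1-\theta_n\ge(1+2v)^{-2dM}$. Since $v$ is bounded on $[\beta_0,\beta_1]$, the claim follows.
\end{proof}

\begin{remark}
The restriction $\beta\ge\beta_0$ in Theorem~\ref{thm:ineq} cannot be dropped. If diagonal neighbors are coupled with strength $-J<0$, their correlation is $-\beta J+O(\beta^2)$ as $\beta\to0$. So the first Griffiths inequality fails at high enough temperature. This is why small $\beta$ is treated separately in Claim~\ref{cl:ends}.
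\end{remark}

\begin{remark}
The value of $\epsilon$ given by the proof is very small, and we do not determine whether the magnetization vanishes at $\beta_c$. The special configuration in the proof of Claim~\ref{cl:edge} gives a margin $\log q$ for any cluster weight $q>1$. However, we also used that every even function of Ising spins is a function of the indicators $\chi_e$. This fails for general color-symmetric perturbations of the Potts model with $q\ge3$, which we leave open.
\end{remark}

\end{document}
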